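\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

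\title[Blowup at and below the threshold]{Finite-time blowup at and below the threshold for the intercritical inhomogeneous NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing equation
\[
i\partial_t u+\Delta u+|x|^{-b}|u|^pu=0
\]
in $H^1(\R^d)$, for all $d\geq1$, all $0\leq b<\min\{2,d\}$, and all intercritical powers $p$. We show that a solution at or below the mass-energy threshold, with gradient larger than that of the ground state, either blows up in finite time in both directions or agrees with a single exceptional solution $Q^+$ up to symmetries. Neither radial symmetry nor finite variance is assumed.

This removes the last hypothesis from the threshold classification of Campos and Murphy. For $b=0$, it proves the finite-time blowup conjecture of Holmer and Roudenko in the whole range $0<s_c<1$. That conjecture was recently established for $s_c\leq\frac12$.
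\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the focusing inhomogeneous nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
\begin{cases} i\partial_t u+\Delta u+|x|^{-b}|u|^pu=0,\\ u|_{t=0}=u_0\in H^1(\R^d),\end{cases}
\end{equation}
where throughout
\begin{equation}\label{range}
d\geq1,\qquad 0\leq b<\min\{2,d\},\qquad p>0,\qquad s_c:=\tfrac d2-\tfrac{2-b}{p}\in(0,1).
\end{equation}
The choice $b=0$ gives the usual power-type NLS. The flow conserves the mass and energy
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\tfrac12|\nabla u|^2-\tfrac1{p+2}|x|^{-b}|u|^{p+2}\,dx.
\]

Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $-Q+\Delta Q+|x|^{-b}Q^{p+1}=0$. We are interested in data satisfying
\begin{equation}\label{hyp}
\begin{gathered}
M(u_0)^{\frac{1-s_c}{s_c}}E(u_0)\leq M(Q)^{\frac{1-s_c}{s_c}}E(Q),\\
\|u_0\|_{L^2}^{1-s_c}\|\nabla u_0\|_{L^2}^{s_c}>\|Q\|_{L^2}^{1-s_c}\|\nabla Q\|_{L^2}^{s_c}.
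\end{gathered}
\end{equation}
We speak of \emph{threshold} or \emph{sub-threshold} data according to whether equality holds in the first line.

In the sub-threshold case, virial arguments give finite-time blowup for data of finite variance and, with some restrictions on $d$ and $p$, for radial data \cite{Gla,OT,HR08,Far,Dinh}. For general data they give only that the solution blows up or is unbounded in $H^1$ \cite{HR10,DWZ,DK}; see \cite{GI} for the threshold. Holmer and Roudenko \cite{HR10} conjectured, for the $3d$ cubic NLS, that blowup always occurs in finite time. The corresponding conjecture for $b>0$ is recorded in \cite{DK}.

Bai and Li \cite{BL} proved the conjecture for $b>0$ and $p\leq\frac4d$. Recently Yang \cite{Yang} proved it for the $3d$ cubic NLS, using a virial multiplier that depends on the solution. Liu and Yang \cite{LY} extended this to $b=0$, $d\geq2$ and $0<s_c\leq\frac12$, and explained why the method stops at $s_c=\frac12$. These three results concern sub-threshold data. For negative energy in the mass-critical case, see \cite{MC}.

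The study of threshold solutions goes back to Duyckaerts and Merle \cite{DM}. For \eqref{NLS} with $b=0$, they were classified in \cite{DR,CFR}. Campos and Murphy \cite{CM} treated $d=3$, $p=2$ and $0<b<\frac12$, and Campos, Farah and Murphy \cite{CFM} extended this to $0<b<1$. In each of these four papers, the classification under \eqref{hyp} assumes that $u_0$ is radial or that $xu_0\in L^2$.

We classify all solutions satisfying \eqref{hyp}, for all parameters in \eqref{range}. We begin with the exceptional solution.

\begin{theorem}\label{T:exist}
Assume \eqref{range}. There is a radial solution $Q^+$ to \eqref{NLS}, with maximal lifespan $(T_-,\infty)$ for some $-\infty<T_-<0$, such that
\[
M(Q^+)=M(Q),\quad E(Q^+)=E(Q),\quad \|\nabla Q^+(t)\|_{L^2}>\|\nabla Q\|_{L^2},\quad xQ^+(t)\in L^2,
\]
and $\|Q^+(t)-e^{it}Q\|_{H^1}\lesssim e^{-ct}$ for some $c>0$ and all $t\geq0$.
\end{theorem}

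\begin{theorem}[Classification of unconstrained dynamics]\label{T:main}
Assume \eqref{range}, and let $u_0\in H^1(\R^d)$ satisfy \eqref{hyp}. Then either $u$ blows up in finite time in both time directions, or $u=Q^+$ up to symmetries.
\end{theorem}

The symmetries in question are scaling, phase rotation, time translation, time reversal and, if $b=0$, space translation.

\begin{corollary}\label{C:sub}
Assume \eqref{range}. Every sub-threshold solution satisfying \eqref{hyp} blows up in finite time in both directions. In particular, so does every nonzero $H^1$ solution with $E(u_0)\leq0$.
\end{corollary}

Combined with \cite{CM,CFM}, Theorem~\ref{T:main} gives the threshold classification for the $3d$ cubic equation with no extra hypothesis. Here $Q^-$ is the solution from those papers that converges to $e^{it}Q$ as $t\to\infty$ and scatters as $t\to-\infty$.

\begin{corollary}\label{C:cubic}
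Let $d=3$, $p=2$, $0<b<1$, and let $u_0\in H^1$ be any threshold datum. Compare $\|u_0\|_{L^2}^{1-s_c}\|\nabla u_0\|_{L^2}^{s_c}$ with the same quantity for $Q$.
\begin{itemize}
\item[i)] If it is smaller, $u$ scatters in both directions or is $Q^-$ up to symmetries.
\item[ii)] If it is equal, $u$ is $e^{it}Q$ up to symmetries.
\item[iii)] If it is larger, $u$ blows up in finite time in both directions or is $Q^+$ up to symmetries.
\end{itemize}
\end{corollary}

\begin{remark}
Parts i) and ii) are quoted from \cite{CM,CFM}; we prove nothing new about the scattering side of the threshold. Theorem~\ref{T:main} completes the intercritical classification of \cite{DR,CFR} in the same way. Theorem~\ref{T:exist} was known for the parameters treated in \cite{DR,CFR,CM,CFM}.
\end{remark}

The proof has three parts.

In the first (Section~\ref{S:virial}), we adapt the multiplier of \cite{Yang,LY} to the weight $|x|^{-b}$ and to the threshold, where the error must vanish at the ground state. The resulting virial estimate holds at all times if $(d-1)p\leq4$. If $(d-1)p>4$, it holds only when the kinetic energy is below a prescribed level.

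The second part (Section~\ref{S:average}) contains the main new idea. It controls the times of large kinetic energy when $(d-1)p>4$. After averaging in time, conservation of momentum says that the stress tensor is nearly divergence-free. Where such a tensor concentrates more strongly than on a surface, it has rank at most one. When $(d-1)p>4$, a stress of rank at most one carries positive energy, comparable to its kinetic part, so conservation of energy limits this concentration. Where there is no such concentration, the nonlinearity is subcritical.

The link between rank and dimension for divergence-free measures is due to De Philippis and Rindler \cite{DPR} and Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}. We need a quantitative version with error terms, which we prove from scratch. The splitting into concentrated and regular points is in the spirit of \cite{CKN}.

In the third part, we show that forward-global solutions converge exponentially to the ground state (Section~\ref{S:converge}), construct one such solution (Section~\ref{S:special}), and prove that it is unique (Section~\ref{S:unique}). We use neither modulation theory nor derivatives of the nonlinear term, and so the singularity of $|x|^{-b}$ imposes no restriction on $b$. Section~\ref{S:final} concludes.

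\section{Preliminaries}

We write $A\lesssim B$ for $A\leq CB$. Constants may depend on $d,p,b$ and on the energy of the solution. We denote by $\cM$ the uncentered Hardy--Littlewood maximal operator and by $\langle f\rangle_B$ the average of $f$ over $B$. For a ball or interval $B$, its concentric dilate is $kB$. We set
\[
V=|x|^{-b},\quad q=p+2,\quad F(u)=V|u|^pu,\quad \nu=\tfrac{dp+2b}4=1+\tfrac{ps_c}2,
\]
\[
K(f)=\int|\nabla f|^2,\qquad N(f)=\tfrac2q\int V|f|^q,\qquad\text{so that}\quad 2E=K-N.
\]
By \eqref{range}, we can fix $\tilde q>q$, with $\tilde q<\frac{2d}{d-2}$ if $d\geq3$, such that $b<d(1-q/\tilde q)$. Then $V\in L^{(\tilde q/q)'}_{\rm loc}$.

\subsection{The ground state}
We use the following classical facts; see \cite{Wei,GS,Far}, and \cite{Kwo,Yan,Gen,Tol} for uniqueness. The function $Q$ is unique and bounded, and $Q$ and $\nabla Q$ decay exponentially. It satisfies
\[
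K_Q:=K(Q)=\nu N(Q),\qquad M(Q)=(\tfrac q2-\nu)N(Q).
\]
The sharp Gagliardo--Nirenberg inequality states that
\begin{equation}\label{GN}
D(f):=\frac{K_Q}{\nu}\Bigl(\frac{K(f)}{K_Q}\Bigr)^{\nu}\Bigl(\frac{M(f)}{M(Q)}\Bigr)^{\frac q2-\nu}-N(f)\geq0\qtq{for}f\in H^1.
\end{equation}
If $D(f)=0$, $M(f)=M(Q)$ and $K(f)=K_Q$, then $f=e^{i\theta}Q(\cdot-x_0)$, with $x_0=0$ when $b>0$.

\subsection{Well-posedness and the virial identity}
By \cite{GS} and \cite[Chapter 4]{Caz}, equation \eqref{NLS} has a maximal solution $u\in C(I;H^1)\cap C^1(I;H^{-1})$. It depends continuously on $u_0$ and is unique among $L^\infty_tH^1_x$ weak solutions. Moreover, $K(u(t))\to\infty$ at any finite endpoint of $I$.

We have $\partial_t|u|^2=-2\dv\Im(\bar u\nabla u)$. For a vector field $X$, put
\[
\cP[X,u]=2\Im\int\bar u\,X\cdot\nabla u,\qquad A_{jk}=4\Re(\partial_j\bar u\,\partial_ku),\qquad P=\tfrac{2p}qV|u|^q.
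\]
The matrix $A$ is symmetric and nonnegative, and $\int P=pN(u)$. The local conservation law for momentum reads $\frac{d}{dt}\cP[X,u]=\cF[X,u]$, where
\begin{equation}\label{virial}
\cF[X,u]=\int\nabla X:(A-P\,\Id)-\tfrac{2b}p\int\frac{x\cdot X}{|x|^2}P+\int\nabla\dv X\cdot\nabla|u|^2.
\end{equation}
This holds for $H^1$ solutions if $X$ is smooth and bounded with bounded derivatives, provided $X(0)=0$ when $b>0$. It also holds for $X=x$ if $xu\in L^2$. As usual, one justifies it by regularizing $V$ and the data.

\subsection{Unconstrained solutions}
After rescaling, \eqref{hyp} becomes
\begin{equation}\label{unc}
M(u)=M(Q),\qquad E(u)\leq E(Q),\qquad K(u_0)>K_Q.
\end{equation}
We call such solutions \emph{unconstrained}, and abbreviate $K=K(t)=K(u(t))$. If $K(t)=K_Q$ at some time, then $D(u(t))\leq0$ and $u$ is a standing wave. Hence $K>K_Q$ on all of $I$. We define
\begin{equation}\label{delta}
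\delta(t)=\nu N(u(t))-K(t)=(\nu-1)(K-K_Q)+2\nu\,(E(Q)-E(u))>0.
\end{equation}
Then $\cF[x,u]=-4\delta$, $N(u)\lesssim K$, and $K\sim1+\delta$. Also $K\lesssim\delta$ whenever $K\geq2K_Q$.

Part (ii) of the next lemma is a version of Banica's inequality \cite{Ban}.

\begin{lemma}\label{L:basic}
Let $u$ be unconstrained.
\begin{itemize}
\item[(i)] If $\delta(t)\leq1$, then $D(u)\lesssim\delta^2$ and $\|\Delta u-u+F(u)\|_{H^{-1}}\lesssim\delta$.
\item[(ii)] At all times, $\||u|^{-1}\Im(\bar u\nabla u)\|_{L^2}\lesssim\delta$.
\item[(iii)] For some $C>0$, $\min\{\delta(t),1\}^C\lesssim\int_t^{t+1}\delta$ whenever $[t,t+1]\subset I$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $y=K/K_Q$. Since $N\geq K-2E(Q)$, we have
\[
D(u)\leq\tfrac{K_Q}\nu[y^\nu-1-\nu(y-1)]\lesssim\delta^2.
\]
The functional $D$ is nonnegative and has Lipschitz derivative on an $H^1$-ball of fixed radius about $u$. Thus $\|D'(u)\|_{H^{-1}}\lesssim\delta$. Finally, $\frac12D'(u)=-y^{\nu-1}\Delta u+y^\nu u-F(u)$ and $y=1+O(\delta)$.

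(ii) The square of the left side is $K(u)-K(|u|)$. This is $O(\delta)$ if $\delta\geq1$. If $\delta\leq1$, use (i) and $0\leq D(|u|)\leq D(u)-\frac1\nu[K(u)-K(|u|)]$.

(iii) On an interval where $\delta\leq1$, $u$ is bounded in $H^1$ and Lipschitz in $H^{-1}$, hence H\"older continuous in $L^2$. Applying \eqref{GN} to differences, we see that $N(u)$, and so $\delta$, is uniformly H\"older continuous there. Thus for $a\leq1$, it takes a time $\gtrsim a^{C-1}$ for $\delta$ to fall from $a$ to $a/2$.
\end{proof}

\section{A virial estimate adapted to the solution}\label{S:virial}

The goal of this section is the following.

\begin{proposition}\label{P:virial}
Let $u$ be unconstrained. There exist $c,C_0,\Lambda_0>0$ with the following property. For each $\Lambda\geq\Lambda_0$ there is a function $\cP:I\to\R$ such that $|\cP|\leq C_\Lambda\sqrt K$ and
\begin{equation}\label{mainvirial}
\cP(t_2)-\cP(t_1)\leq-c\int_{t_1}^{t_2}\delta\,dt+C_0\int_{t_1}^{t_2}K\one_{K>\Lambda}\,dt\qtq{for}t_1<t_2.
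\end{equation}
If $(d-1)p\leq4$, the last term may be omitted.
\end{proposition}

The following one-dimensional construction and its proof are due to Yang \cite{Yang} and Liu--Yang \cite{LY}. We include the argument for completeness.

\begin{lemma}\label{L:mult}
Let $0<\theta_0<\theta_1$ and $n=\log(\theta_1/\theta_0)\geq1$. Let $\rho=f^2$, where $f\in H^1(\R)$ is even and positive, and put $m(s)=\int_0^s\rho$. One can associate with $\rho$ an odd function $X$ such that, with $\omega=1-X'$:
\begin{itemize}
\item[(a)] $0\leq\omega\leq1$, $\omega=0$ on $\{\rho\geq\theta_1\}$, and $|X|\leq\theta_0^{-1}\|\rho\|_{L^1}$;
\item[(b)] $\|f\omega'\|_{L^2}+\theta_0^{1/2}\|\omega'\|_{L^2}\lesssim n^{-1}\|f'\|_{L^2}$;
\item[(c)] for two such densities with $m-\tilde m\in L^2$,
\[
\int(X-\tilde X)(m-\tilde m)\geq0\qtq{and}\|X-\tilde X\|_{L^2}\leq\theta_0^{-1}\|m-\tilde m\|_{L^2}.
\]
\end{itemize}
\end{lemma}

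\begin{proof}
Let $\rho_h(s)=2\int_0^1(1-y)\rho(s+hy)\,dy$ and $\rho^*=\sup_{h\in\R}\rho_h\geq\rho$. The supremum is attained, and $\rho^*\to0$ at infinity. Since $|\partial_s\rho_h|\lesssim\cM\rho'\in L^2$ uniformly in $h$, the function $\rho^*$ is locally absolutely continuous. We claim that
\begin{equation}\label{fisher}
|\rho'|+|(\rho^*)'|\lesssim\sqrt{\rho^*}\,\cM f'\quad\text{a.e.}
\end{equation}
At almost every $s$ we have $(\rho^*)'=\partial_s\rho_h$ for a maximizing $h$, and the case $h=0$ is clear. For $h\neq0$, put $\rho^\flat=\int_0^1\rho(s+hy)\,dy$. Then
\[
h\partial_h\rho_h=2(\rho^\flat-\rho_h)\qtq{and}h\partial_s\rho_h=2(\rho^\flat-\rho).
\]
The first expression vanishes at a maximizer, so $|(\rho^*)'|=2(\rho^*-\rho)/|h|$. As $\sqrt{\rho^*}-f\leq|h|\cM f'$, we obtain \eqref{fisher}.

For $\theta>0$, let $H(s)=\frac12s^2-\theta^{-1}\int_0^sm$, with convex envelope $\hat H$. By Taylor's formula,
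\[
H(s+h)-H(s)-hH'(s)=\tfrac12h^2(1-\rho_h(s)/\theta).
\]
Thus $\hat H=H$ exactly on $\{\rho^*\leq\theta\}$, and $\hat H'=H'$ there. On each component of the bounded open set $\{\rho^*>\theta\}$, $\hat H$ is affine. Hence $X_\theta:=s-\hat H'$ is odd and Lipschitz, with
\[
1-X_\theta'=(1-\rho/\theta)\one_{\rho^*\leq\theta}\in[0,1],\qquad X_\theta-m/\theta=W',\qquad W:=H-\hat H\geq0.
\]
The function $W$ has compact support, and $X_\theta'=1$ where $W>0$. Therefore
\[
\int(X_\theta-\tilde X_\theta)(W-\tilde W)'=-\int W(1-\tilde X_\theta')-\int\tilde W(1-X_\theta')\leq0,
\]
that is, $\theta\|X_\theta-\tilde X_\theta\|_{L^2}^2\leq\int(X_\theta-\tilde X_\theta)(m-\tilde m)$.

Now set $X=\frac1n\int_{\theta_0}^{\theta_1}X_\theta\frac{d\theta}\theta$. Properties (a) and (c) follow by averaging. With $z=\min\{\theta_1,\max\{\theta_0,\rho^*\}\}$, we have $n\omega=\log(\theta_1/z)-\rho\,(z^{-1}-\theta_1^{-1})$. Thus
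\[
n|\omega'|\leq\frac{|\rho'|+|(\rho^*)'|}{\max\{\rho^*,\theta_0\}},
\]
and (b) follows from \eqref{fisher}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:virial}]
We will take $\theta_1$ small and $n$ large, depending on $\Lambda$. We write $o(1)$ for quantities that tend to zero, uniformly in $t$, as $\theta_1\to0$ and $n\to\infty$.

\underline{\emph{Step 1. The functional.}} For $1\leq k\leq d$, define
\[
\rho_k(t,s)=e^{-s^2}+\sum_\pm\int_{x_k=\pm s}|u|^2,\qquad j_k(t,s)=\sum_\pm\pm2\Im\int_{x_k=\pm s}\bar u\,\partial_ku.
\]
Then $\|\partial_s\sqrt{\rho_k}\|_{L^2}^2\lesssim K$, $j_k\in C(I;L^1\cap L^2)$, and $m_k=\int_0^s\rho_k$ satisfies $\partial_tm_k=-j_k$. Let $X_k,\omega_k$ be given by Lemma~\ref{L:mult}, and set
\[
X(t,x)=(X_k(t,x_k))_{k=1}^d,\qquad \cP(t)=\cP[X(t),u(t)]=\tfrac12\sum_k\int X_kj_k\,ds.
\]
This function is continuous, and $|\cP|\lesssim\theta_0^{-1}\sqrt K$.

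By mollification and (b), the identity \eqref{virial} applies to the frozen field $X(t)$. Thus
\[
\cP(t')-\cP(t)=\tfrac12\sum_k\int[X_k(t')-X_k(t)]\,j_k(t')\,ds+\int_t^{t'}\cF[X(t),u(\tau)]\,d\tau.
\]
As $t'\downarrow t$, we have $j_k(t')+\frac{m_k(t')-m_k(t)}{t'-t}\to0$ in $L^2$. By (c), the upper right derivative of $\cP$ at each $t$ is therefore at most $\cF:=\cF[X(t),u(t)]$. It suffices to bound $\cF$ by the integrand in \eqref{mainvirial}.

\underline{\emph{Step 2. The error terms.}} Let $Y_k=x_k-X_k$, so that $0\leq Y_k/x_k\leq1$. Because of the term $e^{-s^2}$, both $\omega_k$ and $Y_k$ vanish for $|x_k|\leq R_1:=\sqrt{\log(1/\theta_1)}$, and we may assume $R_1\geq1$. We have $\cF=-4\delta-\sum_k\cF_k$, where
\[
\cF_k=4\int\omega_k|\partial_ku|^2+\int\omega_k'\,\partial_k|u|^2-\int\Bigl(\omega_k+\tfrac{2b}p\frac{x_kY_k}{|x|^2}\Bigr)P.
\]
By (b) and the unweighted Gagliardo--Nirenberg inequality,
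\begin{equation}\label{err1}
\|\omega_k'u\|_{L^2}\leq o(1)\sqrt K,\qquad b\int\frac{|Y_k|}{|x|}P\lesssim bR_1^{-b}K^{\frac{dp}4}=o(1)K^{\frac{dp}4}.
\end{equation}
We also have
\begin{equation}\label{err2}
\int\omega_kP\leq o(1)K^{C},\qtq{with}C=1\text{ if }(d-1)p\leq4.
\end{equation}
Indeed, on $S=\{\omega_k(x_k)\neq0\}$ we have $V\leq1$ and $\rho_k<\theta_1$. If $d=1$, then $|u|^2\leq\theta_1$ on $S$, and \eqref{err2} follows. If $d\geq2$, the Gagliardo--Nirenberg inequality on the hyperplanes $x_k=s$ gives
\[
\int_S|u|^{2+\frac4{d-1}}\lesssim\theta_1^{\frac2{d-1}}K.
\]
We interpolate this with $L^2$ if $(d-1)p\leq4$, and with $L^{\tilde q}$ otherwise.

\underline{\emph{Step 3. Times with $K\leq\Lambda$.}} At these times Step 2 gives
\begin{equation}\label{Fk}
\cF_k=4\int\omega_k|\partial_ku|^2+o(1).
\end{equation}
So for any fixed $\delta_0>0$, we can arrange that $\cF\leq-3\delta$ whenever $\delta\geq\delta_0$.

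Suppose now that $\delta\leq\delta_0\leq1$. We need only consider those $k$ with $\cF_k<0$. For these, \eqref{Fk} and Step 2 show that
\[
\mathfrak e:=\int\omega_k|\partial_ku|^2+|\omega_k'u|^2+\Bigl(\omega_k+b\frac{|Y_k|}{|x|}\Bigr)P\,dx=o(1).
\]
For $|h|\leq\frac12$, define $u_h$ by $u_h(x+hY_ke_k)=(1+h\omega_k)^{-1/2}u(x)$. Then $M(u_h)=M(u)$, and
\begin{align*}
K(u_h)&=\sum_{j\neq k}\int|\partial_ju|^2+\int(1+h\omega_k)^{-2}\Bigl|\partial_ku-\frac{h\omega_k'u}{2(1+h\omega_k)}\Bigr|^2,\\
N(u_h)&=\tfrac2q\int V(x+hY_ke_k)(1+h\omega_k)^{-\frac p2}|u|^q.
\end{align*}
Both expressions have first derivative $O(\sqrt{\mathfrak e})$ and second derivative $O(\mathfrak e)$ in $h$. The derivative of their difference at $h=0$ is $-\frac12\cF_k$. Hence $g(h)=D(u_h)$ satisfies
\[
g\geq0,\qquad g(0)\lesssim\delta^2,\qquad g'(0)=-\tfrac12\cF_k+O(\delta\sqrt{\mathfrak e}),\qquad|g''|\lesssim\mathfrak e.
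\]
Taking $h=\pm\delta/(2\delta+\sqrt{\mathfrak e})$, we find $|\cF_k|\lesssim\delta(\delta+\sqrt{\mathfrak e})$. Thus $\cF\leq-3\delta$ in this case too, once $\delta_0$ is fixed small enough.

\underline{\emph{Step 4. Times with $K>\Lambda$.}} We always have $|\cF|+\delta\leq C_0K$, with $C_0$ independent of $\theta_1$ and $n$. This proves \eqref{mainvirial}.

It remains to treat $(d-1)p\leq4$. If $dp\leq4$, then \eqref{err1} and \eqref{err2} give $\cF\leq-4\delta+o(1)K$. If $dp>4$, we discard the second term in \eqref{virial}, using $x\cdot X\geq0$, and obtain
\[
\cF\leq4K-dpN+o(1)K=(4-dp+o(1))K+2dpE(u).
\]
In either case $\cF\leq-c\delta$ if $\Lambda_0$ is large.
\end{proof}

\section{Large kinetic energy is rare}\label{S:average}

Throughout this section we assume $(d-1)p>4$, so that $d\geq2$. We will show that the last term in \eqref{mainvirial} can be absorbed.

\begin{proposition}\label{P:rare}
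Let $u$ be unconstrained and defined on $[0,\infty)$, and let $\eps>0$. There are arbitrarily large $\Lambda$ such that
\[
\int_3^TK\one_{K>\Lambda}\,dt\leq\eps\int_3^T\delta\,dt+C\qtq{for all}T\geq3,
\]
with $C$ independent of $T$.
\end{proposition}

For $0\leq\mu\in L^1(\R^d)$ we write $\mu(B)=\int_B\mu$ and $\|\mu\|=\int\mu$, and $\inf_B\mu$ denotes the essential infimum. A vector field $X$ is \emph{adapted} to a ball $B$ of radius $r$ if $X\in C_c^\infty(B)$ and $|\nabla^kX|\leq r^{1-k}$ for $0\leq k\leq3$.

\subsection{Concentration of nearly divergence-free tensors}
The first lemma does not involve the equation.

\begin{lemma}\label{L:geom}
Let $1<\gamma<2$ and $0<\eps<1$. There exists $\eta=\eta(d,\gamma,\eps)>0$ such that the following holds. Let $\bA$ be a field of nonnegative symmetric matrices, let $\bP\geq0$, and suppose $\tr\bA+\bP\leq\mu\in L^1(\R^d)$. Let $\Omega\subset\R^d$ and $\varrho,C_1>0$, and assume that
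\begin{equation}\label{H}
\Bigl|\int\nabla X:(\bA-\bP\,\Id)\Bigr|\leq\eta\,\mu(B)+C_1|B|\inf_B\mu
\end{equation}
whenever $X$ is adapted to a ball $B$ with center in $\Omega$ and radius at most $\varrho$. Put
\[
G=(d-1)\bP-\tr\bA.
\]
Then there is a Borel function $\Theta:\R^d\to[0,1]$, equal to $1$ outside the $\varrho$-neighborhood of $\Omega$, such that:
\begin{itemize}
\item[(i)] $\int(1-\Theta)G\leq\eps\|\mu\|$;
\item[(ii)] if $x\in\Omega$ and $\Theta(x)>\eps$, then $\mu(B(x,r))\leq C(r/\varrho)^\gamma\|\mu\|$ for all $r>0$, where $C=C(d,\gamma,\eps,C_1)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\|\mu\|>0$. Call a ball $B$ a \emph{peak} if $\mu(B)>0$ and $\mu(2^kB)\leq2^{k\gamma}\mu(B)$ for all $k\geq1$. Set
\[
U=(\bA,\bP),\qquad\mu_r=e^{r^2\Delta}\mu,\qquad\upsilon_r=(e^{r^2\Delta}U)/\mu_r,
\]
so that $|\upsilon_r|\leq1$. For $L=2^l\geq2$, define
\[
e_r(x)=\Bigl[e^{(1-L^{-2})r^2\Delta}\bigl(|\upsilon_{r/L}-\upsilon_r(x)|^2\mu_{r/L}\bigr)\Bigr](x)\geq0.
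\]
Expanding the square gives $\int e_r=\int|\upsilon_{r/L}|^2\mu_{r/L}-\int|\upsilon_r|^2\mu_r$. Summing over dyadic scales, we get
\begin{equation}\label{carleson}
\sum_{n\geq0}\int e_{2^{-n}r}\leq l\|\mu\|\qtq{for every}r>0.
\end{equation}

\underline{\emph{Step 1. One scale.}} We claim that for each $\eps_1>0$ there is $L=L(d,\gamma,\eps_1)$ with the following property. Suppose $B$ is a peak of radius $r$ such that
\begin{gather}
\int_Be_r\leq L^{-1}\mu(B),\label{good1}\\
\Bigl|\int\nabla X:(\bA-\bP\,\Id)\Bigr|\leq L^{-3}\mu(B)\qtq{for all $X$ adapted to}LB.\label{good2}
\end{gather}
Then $\int\psi G\leq\eps_1\mu(B)$ for every $\psi$ supported in $\overline{2B}$ with $0\leq\psi\leq1$ and $|\nabla\psi|\leq r^{-1}$.

If not, there are counterexamples $(\mu,U,\psi)$ with $L\to\infty$. We normalize them so that $B=B(0,1)$ and $\mu(B)=1$. Then $\mu(B(0,t))\leq(2t)^\gamma$ for $t\geq1$. Along a subsequence, the functions $\psi$ converge uniformly, and $\mu$ and $U$ converge weakly to Radon measures $\mu^\infty\neq0$ and $U^\infty$. By the growth bound, $\mu_{1/L}$ and $\upsilon_{1/L}\mu_{1/L}$ have the same limits.

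By \eqref{good1}, there is $x_L\in B$ with $e_1(x_L)\lesssim L^{-1}$. Thus $|\upsilon_{1/L}-\upsilon_1(x_L)|^2\mu_{1/L}\to0$ in $L^1_{\rm loc}$. We may assume that $\upsilon_1(x_L)$ converges to some $(A_0,P_0)$, where $A_0$ is symmetric and nonnegative. It follows that $U^\infty=(A_0,P_0)\mu^\infty$.

For fixed $X\in C_c^\infty$, the field $X/(C_XL^2)$ is adapted to $LB$ when $L$ is large. So \eqref{good2} gives $(A_0-P_0\Id)\nabla\mu^\infty=0$. In other words, $\mu^\infty$ is invariant under translations by the range of $A_0-P_0\Id$. If this range had dimension at least two, then $\mu^\infty(B(0,t))\gtrsim t^2$ for large $t$, contradicting the growth bound.

Hence $P_0$ is an eigenvalue of $A_0$ of multiplicity at least $d-1$, and so $\tr A_0\geq(d-1)P_0$. The weak limit of $G$ is therefore nonpositive. This contradicts $\int\psi G>\eps_1$ and proves the claim.

\underline{\emph{Step 2. Few peaks are bad.}} Fix $\eps_1$, to be chosen below, and the corresponding $L$. Set $\eta=\frac12L^{-5}$ and $r_n=2^{-n}\varrho/L$. For $n\geq0$, let $\cB_n$ be a maximal family of peaks of radius $r_n$ whose centers lie in $\Omega$ and are $r_n$-separated. For each $n$, the doubles of these balls have bounded overlap.

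Call $B\in\bigcup_n\cB_n$ \emph{bad} if \eqref{good1} or \eqref{good2} fails. We claim that
\begin{equation}\label{bad}
\sum_{B\text{ bad}}\mu(B)\leq C_2\|\mu\|,\qquad C_2=C_2(d,\gamma,L,C_1).
\end{equation}
The balls for which \eqref{good1} fails are handled by \eqref{carleson}.

Let $\cB'$ be the family of balls for which \eqref{good2} fails. For $B\in\cB'$, apply \eqref{H} to $LB$. Since $\eta\mu(LB)\leq\frac12L^{-3}\mu(B)$, we obtain
\[
\langle\mu\rangle_B\leq C_3\inf_B\mu,\qquad C_3=2C_1L^{d+3}.
\]
Now let $y\in B\in\cB'\cap\cB_n$ and $0\leq k\leq n$. Any $B'\in\cB_{n-k}$ containing $y$ lies in $2^{k+2}B$. As $B$ is a peak, for almost every such $y$ we have
\[
\langle\mu\rangle_{B'}\leq16\cdot2^{-k(d-\gamma)}\langle\mu\rangle_B\leq16\,C_3\,2^{-k(d-\gamma)}\mu(y).
\]
We sum over $B'$ and $k$, using $\gamma<d$. Since $B$ was an arbitrary ball of $\cB'$ containing $y$, this gives
\[
\sum_{B\in\cB'}\langle\mu\rangle_B\one_B(y)\lesssim_\gamma C_3\,\mu(y)\quad\text{a.e.}
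\]
Integrating in $y$ proves \eqref{bad}.

\underline{\emph{Step 3. The weight $\Theta$.}} For $B=B(z,r)$, let $\phi_B(x)=\min\{1,(2-|x-z|/r)_+\}$. With $\kappa>0$ small, define
\[
\Theta_0=1,\qquad\Theta_{n+1}=\Theta_n\Bigl(1-\kappa\sum_{B\in\cB_n}\phi_B\Bigr),\qquad\Theta=\lim_n\Theta_n.
\]
If $\kappa$ is small in terms of $d$, each factor lies in $[\frac12,1]$, and
\[
|\nabla\log\Theta_n|\leq C_d\,\kappa\sum_{k<n}r_k^{-1}\leq r_n^{-1}.
\]
So for $B=B(z,r_n)\in\cB_n$ we have $\Theta_n\sim\Theta_n(z)$ on $2B$. In particular, a fixed multiple of $\Theta_n\phi_B/\Theta_n(z)$ may serve as $\psi$ in Step 1. If $B$ is not bad, it follows that
\[
\int\Theta_n\phi_BG\leq C\eps_1\Theta_n(z)\mu(B)\leq C'\eps_1\int\Theta_n\phi_B\,\mu,
\]
with absolute constants $C,C'$. If $B$ is bad, we simply use $\int\Theta_n\phi_BG\leq d\mu(2B)\leq4d\mu(B)$. Since
\[
\kappa\sum_n\sum_{B\in\cB_n}\Theta_n\phi_B=1-\Theta\leq1,
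\]
we conclude that $\int(1-\Theta)G\leq(C'\eps_1+4d\kappa C_2)\|\mu\|$. Choosing first $\eps_1$ and then $\kappa$ gives (i).

\underline{\emph{Step 4. Points with $\Theta>\eps$.}} Let $x\in\Omega$. If $B(x,r_n)$ is a peak and $n\geq0$, then $x$ lies in a ball of $\cB_n$, so $\Theta_{n+1}(x)\leq(1-\kappa)\Theta_n(x)$. If $\Theta(x)>\eps$, this happens for at most $n_0=\kappa^{-1}\log(1/\eps)$ values of $n$.

Put $a_n=r_n^{-\gamma}\mu(B(x,r_n))$ for $n\in\mathbb Z$. Then $a_{n+1}\leq4a_n$, and $a_n\leq r_0^{-\gamma}\|\mu\|$ for $n\leq0$. Whenever $a_n>\sup_{k<n}a_k$, the ball $B(x,r_n)$ is a peak. Hence $\sup_na_n\leq4^{n_0}r_0^{-\gamma}\|\mu\|$, which proves (ii).
\end{proof}

\subsection{The time-averaged stress}
Let $u$ be unconstrained. Fix a closed interval $J$ and a number $\lambda$ such that
\begin{equation}\label{setup}
\tau:=|J|\leq1,\qquad3J\subset I,\qquad\lambda\geq1,\qquad\int_{3J}K\,dt\leq3\lambda\tau.
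\end{equation}
Choose $\chi\in C_c^1(3J)$ with $0\leq\chi\leq1$, $\chi=1$ on $J$, and $|\chi'|\lesssim\tau^{-1}$. With $s=\frac{2d}{d+2}\in[1,2)$, define
\begin{gather*}
\bA=\int\chi A\,dt,\qquad\bP=\int\chi P\,dt,\qquad R=\max\{\sqrt\tau,\tau\sqrt\lambda\},\\
\mu=4\int_{3J}\bigl[\cM(|\nabla u|^s)\bigr]^{2/s}+\bigl[\cM(V^{1/q}u)\bigr]^q+\lambda|u|^2\,dt.
\end{gather*}
Then $\tr\bA+\bP\leq\mu$, and $\|\mu\|\lesssim\lambda\tau$ by the maximal theorem.

The last term in \eqref{virial} is not small at small scales. We get around this by subtracting a local mean from $u$.

\begin{lemma}\label{L:stress}
Let $X$ be adapted to a ball $B$ of radius $r\leq R$, with $X(0)=0$ if $b>0$. Then
\[
\Bigl|\int\nabla X:(\bA-\bP\,\Id)-\tfrac{2b}p\int\frac{x\cdot X}{|x|^2}\bP\Bigr|\lesssim\frac rR\,\mu(B)+\mu(B)^{1-\frac1q}\bigl(|B|\inf_B\mu\bigr)^{\frac1q}.
\]
\end{lemma}

\begin{proof}
Take a real $\varphi\in C_c^\infty(B)$ with $\int\varphi=1$ and $|\varphi|+r|\nabla\varphi|\lesssim|B|^{-1}$. Put
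\[
c(t)=\int u\varphi,\qquad v=u-c,\qquad\psi=\dv X,
\]
and let $\mathcal S(t)$ be the sum of the first two terms in \eqref{virial}. We must bound $\int\chi\mathcal S\,dt$. Note that
\[
2\Im\int\bar v\,X\cdot\nabla u=\cP[X,u]+2\Im\Bigl(\bar c\int\psi u\Bigr),\qquad\frac d{dt}\int\psi u=i\int u\Delta\psi+i\int\psi F(u).
\]
When we differentiate the first identity, the terms $2\Re(\bar c\int u\Delta\psi)$ cancel. Using $\int\psi=0$, we arrive at
\begin{equation}\label{local}
\begin{aligned}
\frac d{dt}\,2\Im\int\bar v\,X\cdot\nabla u=\mathcal S&-\int|v|^2\Delta\psi\\
&+2\Im\Bigl(\overline{c'}\int\psi v\Bigr)+2\Re\Bigl(\bar c\int\psi F(u)\Bigr).
\end{aligned}
\end{equation}

Let $\alpha=\langle|\nabla u|^s\rangle_B^{1/s}$ and $\beta=\langle V^{1/q}|u|\rangle_B$. By the definition of $\mu$,
\begin{equation}\label{floor}
\int_{3J}(\alpha^2+\beta^q)\,dt\leq\inf_B\mu.
\end{equation}
The Sobolev--Poincar\'e inequality and the equation give
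\[
\langle|v|^2\rangle_B^{1/2}\lesssim r\alpha,\qquad|c'|\lesssim r^{-1}\alpha+\langle|F(u)|\rangle_B,\qquad|c|+\langle|v|\rangle_B\lesssim\langle|u|\rangle_B.
\]
Thus the last three terms in \eqref{local} are $\lesssim|B|\alpha^2+\langle|u|\rangle_B\int_B|F(u)|$. Since $b<d$, we have $\langle V\rangle_B\lesssim\inf_BV$ for every ball. So H\"older's inequality gives
\[
\langle|u|\rangle_B\int_B|F(u)|\lesssim|B|^{\frac1q}\beta\Bigl(\int_BV|u|^q\Bigr)^{1-\frac1q}.
\]
Integrate in time, and use \eqref{floor} and $|B|\inf_B\mu\leq\mu(B)$. These three terms then contribute the second term in the claimed bound.

Finally, $\|v\|_{L^2(B)}\lesssim\min\{r\|\nabla u\|_{L^2(B)},\|u\|_{L^2(B)}\}$. After multiplying by $\chi$ and integrating by parts in time, the left side of \eqref{local} contributes at most a constant times
\[
\frac r\tau\int_{3J}\|v\|_{L^2(B)}\|\nabla u\|_{L^2(B)}\,dt\lesssim\min\Bigl\{\frac{r^2}\tau,\frac r{\tau\sqrt\lambda}\Bigr\}\mu(B)\leq\frac rR\,\mu(B).\qedhere
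\]
\end{proof}

We now combine the two lemmas. Let $\sigma=\frac{q/2}{1-q/\tilde q}>1$.

\begin{proposition}\label{P:key}
For every $\eps>0$ there is $C_\eps$ such that \eqref{setup} implies
\[
\int_JK\,dt\leq\eps\lambda\tau+C_\eps\int_{3J}\min\{K,\ \lambda^\sigma,\ \lambda^{1/2}\tau^{-2\sigma}\}\,dt.
\]
\end{proposition}

\begin{proof}
We may assume $\eps<\frac12$, and it suffices to prove the bound with $C\eps$ in place of $\eps$. Fix $\gamma\in(1,2)$ so close to $2$ that
\[
q_\gamma:=2+\tfrac4{d-\gamma}\geq\tilde q\qtq{and}\sigma(1-\tfrac\gamma2)\leq\tfrac12.
\]
As before, let $G=(d-1)\bP-\tr\bA$.

\underline{\emph{Step 1. Near the origin.}} By pigeonholing, there is $r\in[c_\eps R,\eps R]$ such that $\mathcal A=\{r\leq|x|\leq4r\}$ satisfies $\mu(\mathcal A)\leq\eps^q\|\mu\|$. Let $X=x\zeta(x/r)$, where $\zeta\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. A fixed multiple of $X$ is adapted to $B=B(0,2r)$, and $|B|\inf_B\mu\lesssim\mu(\mathcal A)$. Lemma~\ref{L:stress} gives
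\begin{equation}\label{inner}
\int_{|x|<r}G\leq\int_{|x|<r}\bigl[(d+\tfrac{2b}p)\bP-\tr\bA\bigr]\leq C\eps\|\mu\|.
\end{equation}

\underline{\emph{Step 2. Away from the origin.}} Let $\eta$ be as in Lemma~\ref{L:geom}. Take $\Omega=\{|x|\geq3r\}$ and $\varrho=c\eta r\leq r$, with $c$ small. Suppose $X$ is adapted to a ball $B$ centered in $\Omega$ of radius at most $\varrho$. Then $|x\cdot X|/|x|^2\leq c\eta$. So Lemma~\ref{L:stress} and Young's inequality yield \eqref{H}, with $C_1=C_1(\eps)$.

Let $\Theta$ be given by Lemma~\ref{L:geom}, and put $\Omega'=\{x\in\Omega:\Theta(x)>\eps\}$. Note that $\Theta=1$ on $\{|x|<r\}$. We write $G=(1-\Theta)G+\Theta G$, and split the integral of $\Theta G$ over $\{|x|<r\}$, $\mathcal A$ and $\{|x|>4r\}$. Using \eqref{inner}, we find
\[
\int G\leq C\eps\|\mu\|+(d-1)\int_{\Omega'}\bP.
\]
On the other hand, conservation of energy gives
\[
\int G=\int\chi\,\bigl[((d-1)p-4)K-2p(d-1)E(u)\bigr]\,dt.
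\]
Since $(d-1)p>4$, we deduce
\begin{equation}\label{reduce}
\int_JK\,dt\lesssim\eps\lambda\tau+\tau+\int_{3J}\int_{\Omega'}V|u|^q\,dx\,dt.
\end{equation}

\underline{\emph{Step 3. Local mass near points of $\Omega'$.}} Put $\Gamma=\min\{\lambda,\lambda^{1-\gamma/2}\tau^{-2}\}\geq1$, and fix $x\in\Omega'$. Lemma~\ref{L:geom}(ii) gives $\mu(B(x,\ell))\lesssim_\eps\lambda\tau R^{-\gamma}\ell^\gamma$ for all $\ell>0$. Moreover,
\[
\lambda\tau R^{-\gamma}\leq\min\{\lambda,\lambda^{1-\gamma/2}\tau^{-1}\}\qtq{and}\mu(B(x,\ell))\lesssim\lambda\tau.
\]
Together these imply
\begin{equation}\label{frost}
(1+\ell^2/\tau)\,\mu(B(x,2\ell))\lesssim_\eps\Gamma\ell^\gamma\qtq{for}0<\ell\leq1.
\end{equation}

Fix a real $\varphi\in C_c^\infty(B(0,1))$ with $\|\varphi\|_{L^2}=1$ that is a positive constant on $B(0,\frac12)$. Set $a_\ell(t)=\ell^{-d/2}\|\varphi(\frac{\cdot-x}\ell)u(t)\|_{L^2}$ and $g=a_\ell-a_{2\ell}$. Poincar\'e's inequality and local conservation of mass give, respectively,
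\[
|g|\lesssim\ell^{1-\frac d2}\|\nabla u\|_{L^2(B(x,2\ell))}\qtq{and}|g'|\lesssim\ell^{-1-\frac d2}\|\nabla u\|_{L^2(B(x,2\ell))}.
\]
Taking norms in $t\in3J$ and using \eqref{frost}, we get
\[
\|g\|_{L^\infty}^2\lesssim\tau^{-1}\|g\|_{L^2}^2+\|g\|_{L^2}\|g'\|_{L^2}\lesssim_\eps\Gamma\ell^{\gamma-d}\qtq{for}\ell\leq1.
\]
For $\ell\geq1$ we have $a_\ell\lesssim\ell^{-d/2}$, by conservation of mass. Summing over dyadic scales, we conclude that
\[
\langle|u(t)|\rangle_{B(x,\ell)}\lesssim_\eps\Gamma^{\frac12}\ell^{\frac{\gamma-d}2}\qtq{for all}t\in3J,\ \ell>0.
\]

\underline{\emph{Step 4. Potential energy on $\Omega'$.}} We argue as in Hedberg \cite{Hed}. Fix $t\in3J$. For almost every $x$ and all $\ell>0$,
\[
|u(x)|\lesssim\langle|u|\rangle_{B(x,\ell)}+\ell\,\cM(\nabla u)(x).
\]
Inserting Step 3 and optimizing in $\ell$ gives $|u|\lesssim_\eps\Gamma^{1/2}[\cM(\nabla u)]^{2/q_\gamma}$ almost everywhere on $\Omega'$. We integrate and interpolate with $L^2$. Since $K\gtrsim1$, this yields
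\[
\|u\|_{L^q(\Omega')}+\|u\|_{L^{\tilde q}(\Omega')}\lesssim_\eps\Gamma^{\frac12}K^{\frac1{\tilde q}}.
\]
Splitting $V$ at $|x|=1$ and using the inequalities of H\"older and Young, we obtain
\[
\int_{\Omega'}V|u|^q\leq C_\eps\Gamma^{\frac q2}K^{\frac q{\tilde q}}\leq\eps K+C_\eps\Gamma^\sigma.
\]
The left side is also $O(K)$, so it is at most $\eps K+C_\eps\min\{K,\Gamma^\sigma\}$. Now substitute into \eqref{reduce}, and note that $1\leq\Gamma^\sigma\leq\min\{\lambda^\sigma,\lambda^{1/2}\tau^{-2\sigma}\}$.
\end{proof}

\subsection{An a priori bound and its improvement}

\begin{corollary}\label{C:apriori}
If $J$ is closed, $|J|\leq1$ and $5J\subset I$, then $\int_JK\,dt\lesssim|J|^{-4\sigma}$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{P:key} with $\lambda=1+\tau^{-1}\int_{3J}K$. By Young's inequality,
\[
\int_JK\leq2\eps\int_{3J}K+C_\eps|J|^{-4\sigma}.
\]
For a compact interval $I'\subset I$, let $S<\infty$ be the supremum of $|J|^{4\sigma}\int_JK$ over all $J$ with $|J|\leq1$ and $5J\subset I'$. Each $3J$ is the union of nine intervals $J'$ of length $|J|/3$, and these satisfy $5J'\subset5J$. Thus $S\leq18\cdot3^{4\sigma}\eps S+C_\eps$. Choosing $\eps$ small bounds $S$ independently of $I'$.
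\end{proof}

The remaining step is a covering argument of the type used by Gehring \cite{Geh}.

\begin{proof}[Proof of Proposition~\ref{P:rare}]
By Corollary~\ref{C:apriori}, there is $\lambda_0\geq1$ such that $\int_JK\leq\lambda_0$ for all $J\subset[2,\infty)$ with $|J|\leq1$. Let $\lambda\geq20\lambda_0$.

For $t\in[3,T]$ with $K(t)>\lambda$, let $J$ be the longest interval centered at $t$, of length at most $1$, on which $K$ has average at least $\lambda$. Then $|J|\leq\frac1{20}$. By maximality,
\[
\int_JK=\lambda|J|,\qquad\int_{3J}K\leq3\lambda|J|,\qquad\int_{15J}K\leq15\lambda|J|.
\]
Proposition~\ref{P:key} with $\eps=\frac12$ now gives $\lambda|J|\lesssim\int_{3J}\min\{K,\lambda^\sigma\}$. The times at which $K\leq\kappa\lambda$ or $K>\lambda^\sigma/\kappa$ contribute at most $6\kappa\lambda|J|$ to this integral. So for a small fixed $\kappa>0$,
\[
\int_{15J}K\lesssim\int_{3J}K\one_{\kappa\lambda<K\leq\lambda^\sigma/\kappa}.
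\]
By the Vitali lemma, we can select such intervals $J_i$ so that the $3J_i$ are disjoint and the $15J_i$ cover $[3,T]\cap\{K>\lambda\}$. Hence
\begin{equation}\label{levels}
\int_3^TK\one_{K>\lambda}\lesssim\int_2^{T+1}K\one_{\kappa\lambda<K\leq\lambda^\sigma/\kappa}.
\end{equation}

Finally, choose $20\lambda_0\leq\lambda_1<\dots<\lambda_n=\Lambda$ so that the ranges $(\kappa\lambda_j,\lambda_j^\sigma/\kappa]$ are disjoint and lie above $2K_Q$. On these ranges $K\lesssim\delta$. Summing \eqref{levels} over $j$ gives
\[
n\int_3^TK\one_{K>\Lambda}\lesssim\int_2^{T+1}\delta\lesssim\int_3^T\delta+\lambda_0,
\]
with constants independent of $n$ and $T$. It remains to take $n$ large.
\end{proof}

\section{Forward-global solutions converge to the ground state}\label{S:converge}

We return to the full range \eqref{range}. The use of the variance below follows \cite{DM,DR,CM}.

\begin{proposition}\label{P:converge}
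Let $u$ be unconstrained and defined on $[0,\infty)$. Then $E(u)=E(Q)$, and $u$ blows up in finite negative time. Moreover, there are $c>0$ and $Q_\infty=e^{i\theta_0}Q(\cdot-x_0)$, with $x_0=0$ if $b>0$, such that
\[
\|u(t)-e^{it}Q_\infty\|_{H^1}\lesssim_ue^{-ct}\qtq{and}\|xu(t)\|_{L^2}\leq\|xQ_\infty\|_{L^2}\qtq{for}t\geq0.
\]
\end{proposition}

\begin{proof}
In this proof, constants may depend on $u$.

\underline{\emph{Step 1. Integrability of $\delta$.}} Let $y(T)=\int_3^T\delta$. We apply Proposition~\ref{P:virial}; if $(d-1)p>4$, we take $\Lambda$ from Proposition~\ref{P:rare} with $\eps=c/(2C_0)$. This gives
\[
y(T)\lesssim1+|\cP(T)|\lesssim1+\sqrt{y'(T)}\qtq{for all}T\geq3.
\]
If $y$ were unbounded, then $y'\gtrsim y^2$ for all large $T$, and $y$ would become infinite in finite time. Thus $\int_0^\infty\delta<\infty$. It follows from \eqref{delta} that $E(u)=E(Q)$, and from Lemma~\ref{L:basic}(iii) that $\delta(t)\to0$.

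\underline{\emph{Step 2. Convergence.}} Let $v=e^{-it}u$. For large $t$, Lemma~\ref{L:basic}(i) gives $\|\partial_tv\|_{H^{-1}}\lesssim\delta$. As $v$ is bounded in $H^1$, it has a limit $Q_\infty\in H^1$, with
\[
\|v(t)-Q_\infty\|_{L^2}^2\lesssim\int_t^\infty\delta.
\]
Then $M(Q_\infty)=M(Q)$, $N(Q_\infty)=N(Q)$ and $K(Q_\infty)\leq K_Q$. So $Q_\infty$ optimizes \eqref{GN} and has the stated form. Next,
\[
(1-\Delta)(v-Q_\infty)=i\partial_tv+F(v)-F(Q_\infty),
\]
and $\|F(v)-F(Q_\infty)\|_{H^{-1}}\lesssim N(v-Q_\infty)^{1/q}$. By \eqref{GN} and Lemma~\ref{L:basic}(iii), there is $c_1>0$ such that for large $t$,
\begin{equation}\label{rate}
\|v(t)-Q_\infty\|_{H^1}\lesssim\Bigl(\int_t^\infty\delta\Bigr)^{c_1}.
\end{equation}

\underline{\emph{Step 3. Finite variance.}} Let $w_\ell=\min\{|x|,\ell\}$. Local conservation of mass and Lemma~\ref{L:basic}(ii) give $|\frac d{dt}\|w_\ell u\|_{L^2}|\lesssim\delta$, uniformly in $\ell$. Integrating over $[t,\infty)$ and letting $\ell\to\infty$, we obtain
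\[
\|xu(t)\|_{L^2}\leq\|xQ_\infty\|_{L^2}+C\int_t^\infty\delta\qtq{for all}t\in I.
\]
The variance $\mathcal V(t)=\|xu(t)\|_{L^2}^2$ is thus finite, with $\mathcal V'=2\cP[x,u]$ and $\mathcal V''=-8\delta<0$.

A positive, strictly concave function cannot be defined on all of $\R$, so $u$ blows up in finite negative time. On $[0,\infty)$, $\mathcal V$ is positive, concave and bounded. Hence it is increasing and $\mathcal V'\to0$, and so $\mathcal V\leq\|xQ_\infty\|_{L^2}^2$. By Lemma~\ref{L:basic}(ii) again,
\[
8\int_t^\infty\delta=\mathcal V'(t)\lesssim\delta(t)\qtq{for}t\geq0.
\]
Therefore $\int_t^\infty\delta$ decays exponentially, and \eqref{rate} finishes the proof.
\end{proof}

\section{Construction of the special solution}\label{S:special}

In view of Proposition~\ref{P:converge}, we only need one forward-global solution. We obtain it by compactness.

\begin{proposition}\label{P:special}
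There exists a radial unconstrained solution defined on $[0,\infty)$.
\end{proposition}

\begin{proof}
Let $\ell_n\downarrow1$, and let $u_n$ have initial data $\ell_n^{d/2}Q(\ell_nx)$. These data have mass $M(Q)$, kinetic energy $\ell_n^2K_Q$, and energy
\[
\tfrac12K_Q(\ell_n^2-\ell_n^{2\nu}/\nu)<E(Q).
\]
By Proposition~\ref{P:converge} and time reversal, $u_n$ blows up in finite negative time. So for large $n$ there is a smallest $T_n>0$ with $K(u_n(-T_n))=2K_Q$. By continuous dependence, $T_n\to\infty$.

The variance of $u_n$ is concave, and its derivative vanishes at $t=0$ because the data are real. Hence $\|xu_n(-T_n)\|_{L^2}\leq\|xQ\|_{L^2}$. Along a subsequence, $u_n(-T_n)$ therefore converges to a radial function $\phi$, weakly in $H^1$ and strongly in $L^2$. Thus
\[
M(\phi)=M(Q),\qquad E(\phi)\leq E(Q),\qquad N(\phi)=2K_Q-2E(Q)>N(Q).
\]
By \eqref{GN}, $K(\phi)>K_Q$. So $\phi$ satisfies \eqref{unc}.

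The functions $u_n(\cdot-T_n)$ are uniformly bounded in $H^1$ and uniformly Lipschitz in $H^{-1}$ on $[0,T_n]$. By local compactness, a subsequence converges to a weak solution in $L^\infty([0,\infty);H^1)$ with initial data $\phi$. By uniqueness, the solution with data $\phi$ is defined on $[0,\infty)$.
\end{proof}

\section{Uniqueness of the special solution}\label{S:unique}

We work in $L^2$, regarded as a real Hilbert space, and write $w=w_1+iw_2$. Let $\mathcal X=L^{(q/2)'}+L^{(\tilde q/2)'}$. Both exponents are finite and exceed $\max\{1,\frac d2\}$. Let $\mathcal W$ be a real $2\times2$ matrix potential in $L^\infty_t\mathcal X$. By the Strichartz estimates and the usual contraction argument, the equation
\begin{equation}\label{lin}
i\partial_tw+\Delta w-w+\mathcal Ww=0
\end{equation}
is well posed in $L^2$, with solutions in $L^2_{t,\rm loc}(L^q\cap L^{\tilde q})$. Its propagators over times at most $1$ are locally Lipschitz functions of $\mathcal W$. By the inequalities of H\"older and Sobolev, the differential $F'$ maps $H^1$ to $\mathcal X$ and is H\"older continuous on bounded sets.

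Let $T(t)$ be the group corresponding to $\mathcal W=F'(Q)$. Then \eqref{lin} reads $\partial_tw=\cL w$, where
\[
\cL w=L_-w_2-iL_+w_1,\quad L_+=1-\Delta-(p+1)VQ^p,\quad L_-=1-\Delta-VQ^p.
\]

The operator $T(1)-e^{i(\Delta-1)}$ is compact on $L^2$. For potentials in $C_c^\infty$, this follows from Duhamel's formula and local smoothing, and the general case follows by density. Since $T(1)$ is invertible, analytic Fredholm theory shows that the spectrum of its complexification in the open unit disc consists of isolated eigenvalues of finite multiplicity.

Hence there are $\vartheta<1$, arbitrarily close to $1$, for which we have a $T(t)$-invariant splitting $L^2=H_s\oplus H_u$ with $\dim H_s<\infty$ and
\begin{equation}\label{dich}
\|T(n)|_{H_s}\|\lesssim\vartheta^n,\qquad\|T(-n)|_{H_u}\|\lesssim\vartheta^{-n}\qtq{for}n\geq0.
\end{equation}

\begin{lemma}\label{L:spec}
Either $H_s=\{0\}$, or $H_s=\R\cY$, where $T(t)\cY=e^{-e_0t}\cY$ for some $e_0>0$ and $(\cY_1,|x|^2Q)\neq0$.
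\end{lemma}

\begin{proof}
For almost every $t$, the image of a basis of $H_s$ under $T(t)$ lies in $L^q\cap L^{\tilde q}$. So $H_s\subset L^q\cap L^{\tilde q}$, and \eqref{lin} then gives $H_s\subset H^1$. By \eqref{dich}, $\cL$ restricts to an invertible map of $H_s$. The quantities
\[
\Phi(w)=(L_+w_1,w_1)+(L_-w_2,w_2)\qtq{and}(w_1,Q)
\]
are conserved by the flow on $H_s$. They tend to zero as $t\to\infty$, so they vanish on $H_s$.

Let $Z=\{w\in H^1:(w_1,Q)=(\nabla w_1,\nabla Q)=0\}$. For $w\in Z$ we have $D(Q+hw)=h^2\Phi(w)+o(h^2)$, so $\Phi\geq0$ on $Z$. If $w\in H_s\cap Z$, then $w$ minimizes $\Phi$ on $Z$. Varying $w_2$ gives $L_-w_2=0$. Thus $\cL w$ is purely imaginary, and so it also lies in $H_s\cap Z$. Repeating the argument gives $\cL^2w=0$, whence $w=0$.

It follows that $w\mapsto(\nabla w_1,\nabla Q)$ is injective on $H_s$. In particular $\dim H_s\leq1$.

Suppose $H_s=\R\cY$, so that $L_-\cY_2=-e_0\cY_1$ and $L_+\cY_1=e_0\cY_2$. Let $Q_1=x\cdot\nabla Q+\frac d2Q$. This lies in $H^1$, because $x\Delta Q\in L^2$. The equation for $Q$ and its scaling give
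\[
L_-(|x|^2Q)=-4Q_1,\qquad L_+Q_1=-2Q-ps_c(Q-\Delta Q).
\]
Therefore $e_0^2(\cY_1,|x|^2Q)=4(\cY_1,L_+Q_1)=-4ps_c(\nabla\cY_1,\nabla Q)\neq0$.
\end{proof}

\begin{proposition}\label{P:unique}
Let $u^1,u^2$ be unconstrained solutions on $[0,\infty)$ such that $\|u^j(t)-e^{it}Q\|_{H^1}\to0$ as $t\to\infty$. Then $u^1(t)=e^{-it_0}u^2(t+t_0)$ for some $t_0\in\R$.
\end{proposition}

\begin{proof}
Put $v^j=e^{-it}u^j$. By Proposition~\ref{P:converge}, $v^j\to Q$ exponentially in $H^1$. Let $w=v-\tilde v$, where each of $v,\tilde v$ is either $Q$ or a time translate of $v^1$ or $v^2$. Then $w$ solves \eqref{lin} with $\mathcal W=\int_0^1F'(\tilde v+yw)\,dy$. For some $c>0$, independent of these choices,
\[
\|w(t)\|_{L^2}+\|\mathcal W(t)-F'(Q)\|_{\mathcal X}\lesssim e^{-ct}.
\]
Choose $\vartheta\in(e^{-c},1)$ as in \eqref{dich}.

\underline{\emph{Step 1. Asymptotics.}} We use the classical Perron argument. For large integers $n$,
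\begin{equation}\label{step}
w(n+t)=T(t)w(n)+O(e^{-cn}\|w(n)\|)\qtq{in $L^2$, for}0\leq t\leq1.
\end{equation}
Write $w=w^s+w^u$ according to the splitting, and let
\[
y_n=\sup_{k\geq n}\vartheta^{n-k}\|w(k)\|<\infty.
\]
We solve the recursion \eqref{step}, with $t=1$, forward from $n$ in $H_s$ and backward from infinity in $H_u$. By \eqref{dich}, for $k\geq n$,
\[
\vartheta^{n-k}\|w^s(k)\|\lesssim\|w^s(n)\|+e^{-cn}y_n,\qquad\vartheta^{n-k}\|w^u(k)\|\lesssim e^{-cn}y_n.
\]
For large $n$, this gives $y_n\lesssim\|w^s(n)\|$ and then $\|w^u(n)\|\lesssim e^{-cn}\|w^s(n)\|$.

Taking $w=v^1-Q$, which never vanishes, we see that $H_s\neq\{0\}$. So $H_s=\R\cY$, and in general \eqref{step} gives
\[
w^s(n+1)=e^{-e_0}(1+O(e^{-cn}))\,w^s(n).
\]
We conclude that $e^{e_0t}w(t)\to a\cY$ in $L^2$ for some $a\in\R$. Moreover, $a=0$ only if $w$ vanishes for large $t$.

\underline{\emph{Step 2. Matching.}} Let $a_j\neq0$ be the coefficient associated with $w=v^j-Q$. By Proposition~\ref{P:converge} and Cauchy--Schwarz,
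\[
\Re(v^j-Q,|x|^2Q)\leq\|xv^j\|_{L^2}\|xQ\|_{L^2}-\|xQ\|_{L^2}^2\leq0.
\]
Thus $a_j(\cY_1,|x|^2Q)\leq0$. By Lemma~\ref{L:spec}, $a_1$ and $a_2$ have the same sign. Choose $t_0$ with $a_1=e^{-e_0t_0}a_2$. Then $w=v^1-v^2(\cdot+t_0)$ has coefficient zero, so it vanishes for large $t$. Uniqueness for \eqref{NLS} completes the proof.
\end{proof}

\section{Proof of the main results}\label{S:final}

\begin{proof}[Proof of Theorem~\ref{T:exist}]
Apply Proposition~\ref{P:converge} to the solution $u$ from Proposition~\ref{P:special}. Since $u$ is radial, $x_0=0$. The solution $Q^+=e^{-i\theta_0}u$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By scaling, we may assume \eqref{unc}. Suppose that the lifespan of $u$ is unbounded. After time reversal if necessary, $u$ is defined on $[0,\infty)$. By Proposition~\ref{P:converge}, after a phase rotation, and a translation if $b=0$, we have $\|u(t)-e^{it}Q\|_{H^1}\to0$. Proposition~\ref{P:unique} now gives $u(t)=e^{-it_0}Q^+(t+t_0)$ for some $t_0$.
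\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C:sub} and~\ref{C:cubic}]
The symmetries preserve $M^{(1-s_c)/s_c}E$, so a sub-threshold solution cannot agree with $Q^+$. If $E(u_0)\leq0$ and $u_0\neq0$, rescale so that $M(u_0)=M(Q)$. Then \eqref{GN} gives $K\leq N\leq\frac{K_Q}\nu(K/K_Q)^\nu$, so $K>K_Q$ and \eqref{hyp} holds. This proves Corollary~\ref{C:sub}.

Part iii) of Corollary~\ref{C:cubic} is a special case of Theorem~\ref{T:main}. The same theorem identifies our $Q^+$, up to symmetries, with that of \cite{CM,CFM}.
\end{proof}

\end{document}
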